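\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\K}{{\mathcal K}}

\begin{document}

\title[Power improvements of eigenfunction estimates]
{Power improvements of eigenfunction estimates and quantum unique ergodicity on arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hecke eigenfunctions on compact congruence hyperbolic manifolds of orthogonal type obey $L^p$ bounds which improve on the universal ones by a fixed power of the frequency. This holds in every dimension $n\ge2$ and for every $2<p\le\infty$, including the critical exponent $p_c=\frac{2(n+1)}{n-1}$. We also prove arithmetic quantum unique ergodicity for these manifolds. Both results come from an inequality at a single prime, which prevents a Hecke eigenfunction from concentrating on an orbit of a subgroup even when the subgroup is too large for the usual amplification method.
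\end{abstract}

\maketitle

\section{Introduction}

Suppose that $M$ is a compact Riemannian manifold of dimension $n\ge2$, and that $-\Delta e_\la=\la^2e_\la$ with $\|e_\la\|_{L^2(M)}=1$ and $\la\ge1$. Sogge \cite{Sef} proved that
\begin{equation}\label{sogge}
\|e_\la\|_{L^p(M)}\le C\la^{\mu(p)},\qquad
\mu(p)=\max\bigl(\tfrac{n-1}2(\tfrac12-\tfrac1p),\ \tfrac{n-1}2-\tfrac np\bigr).
\end{equation}
The two expressions agree at $p_c=\frac{2(n+1)}{n-1}$, where $\mu(p_c)=1/p_c$. A gain in \eqref{sogge} at this exponent gives a gain for all $p>2$.

If the curvature is nonpositive, logarithmic gains for $p>p_c$ are due to B\'erard \cite{Berard} and to Hassell and Tacy \cite{HT}. The first gain at $p_c$ for all eigenfunctions, a power of $\log\log\la$, was obtained by Sogge \cite{SCrit}, and Blair and Sogge \cite{BS19} raised it to a power of $\log\la$. The optimal powers for spectral windows of width $1/\log\la$ were found by Huang and Sogge \cite{HS}, and for manifolds without conjugate points by Zhang \cite{Zhang}. In negative curvature one expects a gain of a power of $\la$, but such windows cannot give it.

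On arithmetic manifolds the Hecke operators offer another route. Iwaniec and Sarnak \cite{IS} used them to gain a power in the sup-norm bound on surfaces. Their amplification method has been extended to dimension three \cite{BHM}, to many groups of higher rank \cite{BM}, \cite{Mar1}, and, in low dimensions, to geodesic restrictions and to finite $p$ \cite{Mar2}, \cite{HH}. Marshall's general sup-norm theorem \cite{Mar1} concerns quasi-split real groups, which $SO(n,1)$ is only for $n\le3$. For $n\ge4$ we know of no earlier power gain on hyperbolic manifolds, for any exponent.

Let us describe the manifolds that we treat. Let $F\subset\R$ be a totally real number field, and put $N=n+1$. Give $V=F^N$ a symmetric bilinear form $\langle\,\cdot\,,\cdot\,\rangle$ which has signature $(n,1)$ on $V_\R=\R^N$ and is definite under the other embeddings of $F$. We assume that $V$ is anisotropic over $F$, as is automatic if $F\ne{\mathbb Q}$. Let $G=SO(V)$, and regard $\Hn$ as the set of negative lines in $V_\R$. For a compact open subgroup $K$ of the finite adelic points $G({\mathbb A}_f)$, set
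\begin{equation}\label{M}
\X=G({\mathbb A}_f)/K,\qquad M=G(F)\backslash(\Hn\times\X).
\end{equation}
We take $K$ small enough that the action is free. Then $M$ is a compact hyperbolic manifold with finitely many components. For even $n$, every compact arithmetic hyperbolic $n$-manifold is commensurable with such a component.

Fix a $K$-stable lattice $L^0\subset V$, and write $L(x)=gL^0$ for $x=gK\in\X$. There is a finite set $S$ of primes of $F$, containing those above $2$, such that $\X$ is the restricted product of a factor belonging to $S$ and the sets $\X_\p$, $\p\notin S$, of self-dual lattices in the completion $V_\p$. Two such lattices are {\em neighbors} if their intersection has index $q$, the norm of $\p$, in each. The Hecke operator $T_\p$ sums a function over the neighbors in the variable $\X_\p$. These operators are self-adjoint and commute with each other and with $\Delta$. We call their joint eigenfunctions with $\Delta$ {\em Hecke eigenfunctions}. There is an orthonormal basis of $L^2(M)$ consisting of them.

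\begin{theorem}\label{thmLp}
Let $M$ be as in \eqref{M}. There are $\delta>0$ and $C$ such that every normalized Hecke eigenfunction with $\la\ge1$ satisfies
\begin{equation}\label{main}
\|e_\la\|_{L^{p_c}(M)}\le C\la^{\frac{n-1}{2(n+1)}-\delta}.
\end{equation}
Consequently, for each $2<p\le\infty$ there is a $\delta(p)>0$ with $\|e_\la\|_{L^p(M)}\le C\la^{\mu(p)-\delta(p)}$.
\end{theorem}

The main step concerns the mass of $e_\la$ on balls $B(z,r)$ and on the $r$-neighborhoods $\T_r(\sigma)$ of geodesic segments $\sigma$ of length at most one. On a general manifold the best bounds for these masses are $O(r)$ and $O(1)$. In \cite[\S5]{SCrit} Sogge proposed improving the first of them as a way to strengthen the critical estimate.

\begin{proposition}\label{propmass}
There are $\delta>0$ and $C$ such that, for normalized Hecke eigenfunctions and $\la^{-1}\le r\le1$,
\begin{align}
\|e_\la\|^2_{L^2(\T_r(\sigma))}&\le Cr^{\delta},\label{tube}\\
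\|e_\la\|^2_{L^2(B(z,r))}&\le Cr^{1+\delta}.\label{ball}
\end{align}
\end{proposition}

The same method proves the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} for Hecke eigenfunctions on $M$.

\begin{theorem}\label{thmQUE}
Let $\nu$ be a semiclassical measure of a sequence of normalized Hecke eigenfunctions on $M$ with $\la\to\infty$. Over each component of $M$, $\nu$ is a constant multiple of Liouville measure.
\end{theorem}

For $n=2$ this is Lindenstrauss's theorem \cite{Lin}, and for $n=3$ it is due to Shem-Tov and Silberman \cite{STS1}. For $n=4$ they reduced the problem to concentration on totally geodesic hypersurfaces \cite{STS2}. We are not aware of an earlier proof in any dimension $n\ge5$.

Let us explain the difficulty in high dimensions. A point of $M$ has about $q^{n-1}$ neighbors at $\p$. If it is fixed by a rational subgroup $SO(n)$, about $q^{n-2}$ of them lie in the finite set of points forming the orbit of that subgroup. Amplification treats such returns as errors, and it succeeds when their number is at most about $q^{(n-1)/2}$. This fails for $n\ge4$. We shall not estimate the returns at all. They define a symmetric operator on the orbit, and nearly the same operator acts on the next layer of points. In a commutator the two cancel, and the eigenvalue of $T_\p$ drops out as well. What remains has square root size, by Plancherel's theorem over the residue field.

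The other ingredients have precedents. Spreading mass to points at distance one and two goes back to \cite{RS}, \cite{IS} and Bourgain and Lindenstrauss \cite{BL}. Placing approximate returns in an algebraic subgroup is an idea of \cite{BL} and Silberman and Venkatesh \cite{SV}, and a pigeonhole argument over heights like ours appears in \cite{BM}. The deduction of \eqref{main} adapts the weak-type argument of Bourgain \cite{BKak} as used in \cite{SCrit}. The proof of Theorem~\ref{thmQUE} follows the scheme of \cite{Lin} and \cite{STS1}, and it relies on the measure classification of Einsiedler and Lindenstrauss \cite{EL}.

We prove the inequality at one prime in \S2 and Proposition~\ref{propmass} in \S3. The two theorems are proved in \S4 and \S5. Implicit constants depend only on $M$, and $\delta$ may change from line to line. We write $e=e_\la$ and view it as a $G(F)$-invariant function on $\Hn\times\X$.

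\section{The local argument}

Let $\Theta$ be a self-adjoint $F$-linear operator on $V$ which is not a scalar. Since $V$ is anisotropic, self-adjoint operators and isometries of $V$ are semisimple. Call $\p\notin S$ {\em good} for $\Theta$ if its norm $q$ exceeds a large constant depending on $n$, and the minimal polynomial of $\Theta$ is integral at $\p$ and has distinct roots modulo $\p$. All but finitely many primes are good. Put
$$\cO_\p=\{L\in\X_\p:\ \Theta L\subset L\},$$
and let $\cO'_\p$ consist of the lattices at distance one or two from $\cO_\p$ in the neighbor graph. Let $H\subset G(F)$ be a subgroup commuting with $\Theta$, and let $\N\subset\Hn$ be an $H$-invariant Borel set. For an $H$-invariant set $\Y\subset\X$ define
$$m(\Y)=\int_{H\backslash(\N\times\Y)}|e|^2.$$

\begin{proposition}\label{key}
Let $\p$ be good, and let $\Y^\p$ be an $H$-invariant subset of the product of the factors of $\X$ other than $\X_\p$. If $m(\Y^\p\times\cO_\p)<\infty$, then
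\begin{equation}\label{keyineq}
m(\Y^\p\times\cO_\p)\le C\,m(\Y^\p\times\cO'_\p),
\end{equation}
where $C$ depends only on $n$.
\end{proposition}

We first collect some facts about lattices. Let $\varpi$ be a uniformizer at $\p$, let $\F$ be the residue field, and put $\bar L=L/\varpi L$. Brackets denote the span over the integers of $F_\p$. The neighbors of $L$ correspond bijectively to the isotropic lines $\ell\subset\bar L$. Namely, write $L=[a,b]\oplus L^*$ with $a,b$ a hyperbolic pair and $\bar a\in\ell$, and set $L(\ell)=[\varpi^{-1}a,\varpi b]\oplus L^*$. This neighbor is determined by the hyperplane $(L\cap L(\ell))/\varpi L=\ell^\perp$.

Suppose that $L=L_1(\ell)$ and $L_2=L_1(\ell')$ are distinct neighbors of $L_1$. Lifting $\ell$ and $\ell'$ to hyperbolic pairs, we find two possibilities.
\begin{itemize}
\item[(i)] If $\ell\not\perp\ell'$, then $L=[a,b]\oplus L^*$ and $L_2=[\varpi^{-2}a,\varpi^2b]\oplus L^*$. The only common neighbor of $L$ and $L_2$ is $L_1=L(\F\bar a)$.
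\item[(ii)] If $\ell\perp\ell'$, then $L=[a_1,b_1,a_2,b_2]\oplus L^*$ and
$$L_2=[\varpi^{-1}a_1,\varpi b_1,\varpi^{-1}a_2,\varpi b_2]\oplus L^*.$$
The common neighbors are the $q+1$ lattices $L(\ell'')$, where $\ell''$ is a line in the isotropic plane $\Pi=\F\bar a_1+\F\bar a_2$.
\end{itemize}
There are no other common neighbors because $L\cap L_2$ has index $q^2$ in $L$, so that every common neighbor contains it.

A nonzero quadratic form on $\F^k$ takes each value at most $2q^{k-1}$ times. So a lattice has $O(q^{N-2})$ neighbors. Also, the number of paths $L,L_1,L_2$ starting at a given $L$ is $O(q^{2N-4})$ in case (i) and $O(q^{2N-5})$ in case (ii).

Let $\beta(v,w)=\langle\Theta v,w\rangle$. The {\em order} of $L$ is the least $j\ge0$ for which $\varpi^j\beta$ is integral on $L$. Thus $\cO_\p$ consists of the lattices of order zero. If $j>0$, the reduction of $\varpi^j\beta$ is a nonzero symmetric form on $\bar L$, which we call the {\em leading form}. If $L'$ is a neighbor of smaller order, the leading form vanishes identically on the hyperplane $(L\cap L')/\varpi L$. Since a quadratic form has at most two linear factors,
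\begin{equation}\label{descent}
\begin{gathered}
\text{$L$ has at most two neighbors of smaller order,}\\
\text{and at most one if its leading form has rank one.}
\end{gathered}
\end{equation}

Now let $L\in\cO_\p$. As $\p$ is good, the reduction $\bar\Theta$ on $\bar L$ is semisimple and, by Hensel's lemma, not a scalar. Its eigenspaces are therefore proper nondegenerate subspaces. Let $I(L)$ be the set of isotropic lines $y$ with $L(y)\in\cO_\p$. For such a line $L\cap L(y)$ is $\Theta$-stable, so $y$ lies in an eigenspace of $\bar\Theta$. In particular,
\begin{equation}\label{inner}
\#I(L)\lesssim q^{N-3}.
\end{equation}
If $\ell$ is isotropic and the reduction of $\beta$ is nonzero on $\ell$, we call $L(\ell)$ a {\em child} of $L$. It has order two and a leading form of rank one, while the other neighbors of $L$ have order at most one. By \eqref{descent}, a child has exactly one neighbor in $\cO_\p$, its {\em parent}. The quadric of isotropic lines is absolutely irreducible, since $N\ge3$, and the reduction of $\beta$ is not proportional to the form defining it. Hence the number $g(L)$ of children satisfies
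\begin{equation}\label{children}
g(L)\approx q^{N-2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{key}]
We suppress all variables except the one in $\X_\p$. Norms and inner products are those of $L^2(H\backslash(\N\times\Y^\p\times\X_\p))$. Since $H$ acts freely, an invariant sum over pairs of lattices may be carried out in either order inside these integrals.

Let $T_\p e=\tau e$, with $\tau$ real, and let $e_0$ and $e_1$ be the restrictions of $e$ to $\cO_\p$ and $\cO_\p'$, extended by zero. We may assume that $\|e_1\|<\infty$. For functions $f$ on $\cO_\p$ define
$$Af(L)=\sum_{y\in I(L)}f(L(y)).$$
Let $Jf$ be the function which on each child takes the value of $f$ at its parent, and which vanishes elsewhere. Then $\|Jf\|^2\lesssim q^{N-2}\|f\|^2$. Let ${\mathcal R}$ be the restriction of $T_\p Je_0-JAe_0$ to the complement of $\cO_\p$. It is supported in $\cO_\p'$. We claim that
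\begin{equation}\label{comm}
\|{\mathcal R}\|^2\lesssim q^{2N-4}\|e_0\|^2.
\end{equation}

Assume this for the moment. On $\cO_\p$ we have $T_\p Je_0=ge_0$, and so
$$(T_\p-\tau)Je_0=ge_0+{\mathcal R}-J(\tau-A)e_0.$$
The left side is orthogonal to $e$. Therefore
\begin{equation}\label{identity}
(e_0,ge_0)=\bigl(e_1,J(\tau-A)e_0\bigr)-(e_1,{\mathcal R}).
\end{equation}
By the eigenvalue equation, $(\tau-A)e_0(L)$ is the sum of $e$ over the neighbors of $L$ outside $\cO_\p$. Each of these has at most two neighbors in $\cO_\p$, by \eqref{descent}, so $\|(\tau-A)e_0\|^2\lesssim q^{N-2}\|e_1\|^2$. Using \eqref{children} and \eqref{comm} in \eqref{identity}, we get
$$\|e_0\|^2\lesssim\|e_1\|^2+\|e_1\|\,\|e_0\|,$$
and \eqref{keyineq} follows.

It remains to prove \eqref{comm}. For $L_2\notin\cO_\p$ we have
$$T_\p Je_0(L_2)=\sum_{L\in\cO_\p}k(L,L_2)\,e(L),$$
where $k(L,L_2)$ is the number of children of $L$ which are neighbors of $L_2$. Suppose that $k(L,L_2)>0$.

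In case (i), $\beta(a,a)$ is a unit. So $L_2$ has order four and a leading form of rank one. By \eqref{descent} it determines the child $L_1$, and hence $L$.

In case (ii), $L_2$ has order two. Its leading form is the pullback of the nonzero form $\beta|_\Pi$ under the map $\bar L_2\to L_2/(L\cap L_2)\cong\Pi$. If this form has rank two, its radical determines $L\cap L_2$. The matrix $(\langle\Theta a_i,a_j\rangle)$ is then invertible modulo $\varpi$, so that $L=(L\cap L_2)+\Theta(L\cap L_2)$. Again $L_2$ determines $L$. If the form has rank one, let $y\subset\Pi$ be its radical. Then $L(y)$ has order at most one, so it is the unique neighbor of $L_2$ of smaller order. If $L(y)\notin\cO_\p$, there are at most two possibilities for $L$, by \eqref{descent}. If $L(y)\in\cO_\p$, then $L_2$ is a child of $L(y)$.

We conclude that when $L_2$ is not a child, at most two $L$ contribute to ${\mathcal R}(L_2)$. Our count of paths shows that, for each $L$,
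$$\sum_{L_2}k(L,L_2)^2\lesssim q^{2N-4}+(q+1)q^{2N-5}.$$
So these $L_2$ contribute an acceptable amount to \eqref{comm}.

Finally, let $L_2=L_0(\ell)$ be a child of $L_0\in\cO_\p$. By the above, the lattices $L$ that contribute have the form $L_0(y)$ with $y\in I(L_0)$ and $y\perp\ell$. Conversely, any such $L$ is in position (ii) relative to $L_2$, and $\beta|_\Pi$ has rank one. Exactly $q$ of the $q+1$ common neighbors are then children of $L$. Thus
$${\mathcal R}(L_0(\ell))=\sum_{y\in I(L_0)}\bigl(q\,{\bf 1}_{y\perp\ell}-1\bigr)\,e(L_0(y)).$$
Split this sum according to the eigenspace $E\subset\bar L_0$ that contains $y$. There are at most $N$ of these. If $\psi$ is a nontrivial character of $\F$ and $v$ spans $\ell$, then
$$q\,{\bf 1}_{y\perp\ell}-1=\sum_{w\in y\setminus0}\psi(\langle v,w\rangle).$$
So the part of the sum belonging to $E$ is a Fourier transform on $E$, evaluated at the $E$-component of $v$. Since $d=\dim E<N$, each vector of $E$ is the component of at most $2q^{N-d-1}$ isotropic vectors. By Plancherel's theorem on $E$,
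$$\sum_\ell\Bigl|\sum_{y\subset E}\bigl(q\,{\bf 1}_{y\perp\ell}-1\bigr)e(L_0(y))\Bigr|^2\le2q^{N-1}\sum_{y\subset E}|e(L_0(y))|^2,$$
where $y$ ranges over $I(L_0)$. Summing over $E$ and $L_0$ and using \eqref{inner}, we obtain the bound $O(q^{N-1}q^{N-3})\|e_0\|^2$. This proves \eqref{comm}.
\end{proof}

The proof is unchanged for functions with values in a Hilbert space. It also involves $e$ only through the measures $e(z,x)\overline{e(z,x')}\,dz$ and their equivariance. We shall need these remarks in \S5.

\section{Proof of the improved ball and tube estimates}

Fix a compact set $\Omega\subset\Hn$ and a finite set $\X_0\subset\X$ such that $\Omega\times\X_0$ maps onto $M$. Fix also $\e_0>0$ much smaller than the injectivity radius. It suffices to treat segments of length $\e_0$ and small radii.

Let $P=\sqrt{-\Delta}$, and let $\chi_j$ be its spectral projection for $[j,j+1)$. We shall use the standard bound
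\begin{equation}\label{band}
\|\chi_jf\|^2_{L^2(B(z,r))}\lesssim r\|f\|^2_{L^2(M)},\qquad j\ge0,\quad r>0.
\end{equation}
For $r\ge1/j$ it follows from \cite[Lemma 2.2]{SCrit}, and for smaller $r$ from the sup-norm bound for $\chi_j$. The next two lemmas hold for all eigenfunctions.

\begin{lemma}\label{mono}
If $\la^{-1}\le\rho\le r\le\e_0$, then $\|e\|^2_{L^2(B(z,\rho))}\lesssim(\rho/r)\|e\|^2_{L^2(B(z,r))}$.
\end{lemma}

\begin{proof}
We may assume that $r\ge2\rho$. Take an even Schwartz function $\eta\ge0$ with $\eta(0)=1$ and $\hat\eta$ supported in $(-\frac12,\frac12)$. The operator $\K=\eta(r(\la-P))+\eta(r(\la+P))$ multiplies $e$ by a number which is at least one. By finite propagation speed, $\K e=\K({\bf 1}_{B(z,r)}e)$ on $B(z,\rho)$. Splitting $\K$ into unit bands and using \eqref{band} and the Cauchy--Schwarz inequality gives $\|{\bf 1}_{B(z,\rho)}\K\|^2\lesssim\rho/r$.
\end{proof}

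\begin{lemma}\label{overlap}
Let $r\ge\la^{-1}$, and let $\sigma_1,\dots,\sigma_J$ be oriented geodesic segments of bounded length in $\Hn$ which pass near $\Omega$. Suppose that for each $i$ there are at most two $j$ for which some unit tangent vectors of $\sigma_i$ and $\sigma_j$ are within distance $r^{1/2}$. Then, for $x\in\X_0$,
$$\sum_j\|e(\,\cdot\,,x)\|^2_{L^2(\T_r(\sigma_j))}\lesssim1+J^3r^{1/2}.$$
\end{lemma}

\begin{proof}
If a point lies in five of the tubes, two of them cross there at an angle $\gtrsim r^{1/2}$. The intersection of two such tubes lies in a ball of radius $O(r^{1/2})$, which has mass $O(r^{1/2})$ by \eqref{band}. There are at most $J^2$ of these balls, and each point is counted at most $J$ times.
\end{proof}

We say that a vector or matrix over $F$ has {\em height} at most $R$ if it equals $D^{-1}A$, where $D\le R$ is a positive integer and the entries of $A$ are algebraic integers with all conjugates bounded by $R$. The height of a subspace is measured by a basis. In what follows $R$ is large, and exponents denoted by $C$ depend only on $M$.

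There are at most $R^C$ matrices of height at most $R$. Their sums, products, inverses and kernels have height at most $R^C$. Their nonzero entries have size at least $R^{-C}$, by Liouville's inequality. The same is true over extensions of $F$ of bounded degree. By Cramer's rule, if $A$ has height at most $R$, then
\begin{equation}\label{cramer}
{\rm dist}\bigl(v,(\ker A)_\R\bigr)\le R^C|Av|,\qquad v\in V_\R,
\end{equation}
where lengths are Euclidean. We next choose a smallest rational subspace near a given point or segment.

\begin{lemma}\label{hull}
Given $B\ge1$ and $\e>0$, there is a $c>0$ such that the following holds for small $\rho$. Let $Z$ be a point or a segment of length $\e_0$ meeting $\Omega$. Then there are numbers
$$2\rho\le r\le\rho^c,\qquad\rho^{-c}\le R\le r^{-\e},$$
a subspace $U\subset V$ of height at most $R$, and a point or segment $Z'$ within distance $r/2$ of $Z$, such that the line or plane $W$ spanned by $Z'$ lies in $U_\R$. Moreover, if a linear map $A:U\to V$ has height at most $R^B$, then
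\begin{equation}\label{minimal}
|Av|\le R^Br^{1/2}|v|\ \text{ for all }v\in W\quad\Longrightarrow\quad A=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $W_Z$ be the span of $Z$. For $0\le j\le N$ put $r_j=\rho^{4^{-j}}$ and $R_j=\rho^{-c_0B_1^j}$. Here $B_1$ is large in terms of $B$, and $c_0$ is then taken very small. Let $d_j$ be the least dimension of a subspace of height at most $R_j$ whose real span comes within $r_j$ of each unit vector of $W_Z$. Since $N\ge d_0\ge\dots\ge d_N\ge1$, we have $d_j=d_{j+1}$ for some $j<N$.

Let $U$ realize $d_j$, let $R=R_j$, and let $r$ be a large constant times $r_j$. Project $Z$ onto $U_\R$ to obtain $Z'$. If a nonzero $A$ satisfied the hypothesis of \eqref{minimal}, its kernel would be a proper subspace of $U$ of height at most $R^{CB}\le R_{j+1}$. By \eqref{cramer} it would come within $R^{CB}r^{1/2}\le r_{j+1}$ of each unit vector of $W_Z$. This contradicts $d_{j+1}=d_j$.
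\end{proof}

We apply the lemma with $B$ larger than all of the exponents $C$ below, and with $\e$ so small that the finitely many expressions $R^Cr^{a}$, $a>0$, that occur are small. Let $x_0\in\X_0$. Our task is to bound the mass of $e(\,\cdot\,,x_0)$ on the $\rho$-neighborhood of $Z$.

Suppose that $\Theta$, $H$ and $\N$ are as in \S2, with $\Theta$ of height at most $R^C$. Suppose that $\Y\subset\X$ is $H$-invariant, contains $x_0$, and is defined by one condition at each prime. Suppose finally that the condition at $\p$ is membership in $\cO_\p$, apart from $O(\log R)$ primes. Then there are at least $R^{1/2}$ good primes of norm $q\le R$ at which this is the condition. For each of them, change the condition at $\p$ to membership in $\cO_\p'$. The resulting sets are disjoint. Call their union $\Z$. Summing \eqref{keyineq} over these primes and unfolding, we obtain
\begin{equation}\label{amp}
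m(\Y)\lesssim R^{-1/2}m(\Z)\le R^{-1/2}\sum_{x\in\X_0}\ \sum_{\gamma\in\Gamma(x)}\int_{\Omega\cap\gamma\N}|e(z,x)|^2\,dz.
\end{equation}
Here $\Gamma(x)$ is the set of cosets $\gamma\in G(F)/H$ for which $x\in\gamma\Z$ and $\gamma\N$ meets $\Omega$. In each application we shall see that $\#\Gamma(x)\le R^C$. The same count shows that $m(\Y)$ is finite, as Proposition~\ref{key} requires.

Our first choice of these data is the following. Take an orthogonal basis $u_1,\dots,u_k$ of $U$ lying in $L(x_0)$ and having height at most $R^C$. Let $\pi_i$ be the orthogonal projection onto $u_i$, and put
\begin{equation}\label{first}
\begin{gathered}
\Theta=\sum_{i}i\,\pi_i,\qquad H=\{\gamma\in G(F):\ \gamma|_U=1\},\\
\Y=\{x:\ u_1,\dots,u_k\in L(x)\},\qquad\N=\{z:\ d(z,Z')<r\}.
\end{gathered}
\end{equation}
At a good prime where all $\langle u_i,u_i\rangle$ are units, a self-dual lattice contains the $u_i$ if and only if it is stable under the $\pi_i$, or equivalently under $\Theta$. So \eqref{amp} applies, and $m(\Y)$ dominates the mass that we wish to bound.

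A coset $\gamma\in\Gamma(x)$ is determined by the embedding $\iota=\gamma|_U$. We have $q^2\gamma u_i\in L(x)$ for some $q\le R$. Also $\gamma$ is bounded at every archimedean place, because it moves a point of $Z'$ by a bounded distance and the form is definite at the other places. Thus $\iota$ has height at most $R^C$, and $\#\Gamma(x)\le R^C$.

\begin{proof}[Proof of \eqref{tube}]
Let $Z$ be a segment, let $\rho\ge\la^{-1}$, and orient $Z'$. We shall show that the mass on $\T_\rho(Z)$ is $O(R^{-1/2})=O(\rho^{c/2})$.

Begin with \eqref{first}. Suppose that $\gamma,\gamma'\in\Gamma(x)$, and that $\gamma Z'$ and $\gamma'Z'$ have tangent vectors within $r^{1/2}$ of each other. Then, up to sign and an error $O(r^{1/2})$, $\gamma'^{-1}\gamma$ acts on $W$ as a translation along $Z'$ by a bounded distance $s$. Let $\iota$ and $\iota'$ be the corresponding embeddings. Apply \eqref{minimal} to $\iota$ followed by the orthogonal projection onto $(\iota'U)^\perp$. This gives $\iota U=\iota'U$. So $t=\iota'^{-1}\iota$ is an isometry of $U$ of height at most $R^C$.

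If $t=\pm1$ for every such pair, the segments $\gamma Z'$ satisfy the hypothesis of Lemma~\ref{overlap}. The sum in \eqref{amp} is then $O(1+R^Cr^{1/2})=O(1)$, and we are done.

Otherwise fix such a $t\ne\pm1$. We shall find a closed geodesic near $Z$ and use its stabilizer instead. Changing the sign of $t$ if necessary, let $\Theta_0$ equal $t+t^{-1}$ on $U$ and zero on $U^\perp$. Then
$$|(\Theta_0-2\cosh s)v|\lesssim r^{1/2}|v|,\qquad v\in W.$$
The eigenvalues of $\Theta_0$ are real, since those of $t$ are real or of modulus one. By Liouville's inequality, the distinct numbers among these eigenvalues and $2$ are $R^{-C}$-separated, and the spectral projections have norm at most $R^C$. So there is an eigenvalue $\theta$ within $R^Cr^{1/2}$ of $2\cosh s$, and $W$ lies within $R^Cr^{1/2}$ of its eigenspace $W_0$. If $\theta=2$, then \eqref{minimal} gives $t+t^{-1}=2$, whence $t=1$. Therefore $\theta>2$, and $W_0$ is the plane spanned by the axis of $t$.

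Let $\pi$ be the orthogonal projection onto $W_0$, and let $\Theta$ be the sum of the Galois conjugates of $\theta\pi$ over $F$. It agrees with $\Theta_0$ on the eigenspaces belonging to the conjugates of $\theta$ and vanishes on the others. Multiply it by a positive integer, at most $R^C$, so that it preserves $L(x_0)$. It is not a scalar, since $\dim W_0=2<N$. An element of $G(F)$ that preserves $W_0$ commutes with all conjugates of $\pi$. Hence the centralizer $H$ of $\Theta$ in $G(F)$ is exactly the stabilizer of $W_0$. Put
$$\Y=\{x:\ \Theta L(x)\subset L(x)\},$$
and let $\N$ be the $r^{1/3}$-neighborhood of the whole axis. Then \eqref{amp} applies again. Since $\T_\rho(Z)\times\{x_0\}$ lies in $\N\times\Y$ and embeds in $M$, its mass is at most $m(\Y)$.

A coset $\gamma\in\Gamma(x)$ is now determined by $\Theta'=\gamma\Theta\gamma^{-1}$, and $q^4\Theta'$ preserves $L(x)$ for some $q\le R$. The size of $\Theta'$ is at most $R^C$ at every archimedean place. At the indefinite place this follows because we may compose $\gamma$ with a real translation along the axis, which commutes with $\Theta$, so as to make it bounded. Hence $\Theta'$ has height at most $R^C$, and $\#\Gamma(x)\le R^C$. The projections $\gamma\pi\gamma^{-1}$ are distinct and have height at most $R^C$ over $F(\theta)$. They therefore differ by at least $R^{-C}$, which is much larger than $r^{1/6}$. Lemma~\ref{overlap}, with $r^{1/3}$ in place of $r$, bounds the sum in \eqref{amp} by $O(1+R^Cr^{1/6})=O(1)$.
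\end{proof}

For \eqref{ball} we need to know that separated balls share a total mass of $O(r)$. This fails for an eigenfunction concentrated on a geodesic through their centers, but \eqref{tube} has excluded that possibility.

\begin{lemma}\label{balls}
Let $\delta$ be as in \eqref{tube} and let $r\ge\la^{-1/4}$. If $z_1,\dots,z_J$, with $J\le r^{-1}$, are $r^{1/2}$-separated points in a ball of radius $\e_0$ in $M$, then
$$\sum_j\|e\|^2_{L^2(B(z_j,r))}\lesssim r\bigl(1+J^2r^{\delta/4}\bigr).$$
\end{lemma}

\begin{proof}
Let $\K=\eta(\la-P)$, where $\eta(0)=1$ and $\hat\eta\in C_0^\infty((\e_0/2,\e_0))$. Then $\K e=e$. By \cite[Lemma 5.1.3]{SFIO}, up to an error $O(\la^{-\infty})$ the kernel of $\K$ is
$$\la^{\frac{n-1}2}a_\la(z,y)\exp(i\la d(z,y)),$$
where $a_\la$ is bounded in $C^\infty$ and supported where $d(z,y)\approx\e_0$. With $B_j=B(z_j,r)$, \eqref{band} gives $\|{\bf 1}_{B_j}\K\|^2\lesssim r$.

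Put $w=r^{1/4}$. For each $j$ consider the geodesics through $z_j$ and $z_k$, $k\ne j$, in a fixed neighborhood of the given ball. Choose $0\le\psi_j\le1$ equal to one within distance $w$ of these geodesics, supported within distance $2w$ of them, and with derivatives of order $l$ bounded by $O((J/w)^l)$. By \eqref{tube},
$$\sum_j\|{\bf 1}_{B_j}\K(\psi_je)\|^2\lesssim rJ^2w^\delta.$$

Let $S_j={\bf 1}_{B_j}\K(1-\psi_j)$. For $j\ne k$ the kernel of $S_jS_k^*$ is an oscillatory integral in $y$ with phase $\la(d(z,y)-d(z',y))$, where $z\in B_j$ and $z'\in B_k$. On its support, the law of sines shows that $z_j$ and $z_k$ subtend an angle $\gtrsim r^{1/2}w=r^{3/4}$ at $y$. The same is then true of $z$ and $z'$, so the gradient of the phase is $\gtrsim\la r^{3/4}$. Each integration by parts gains a factor $O(\la^{-1}r^{-2})=O(\la^{-1/2})$. Thus $\|S_jS_k^*\|=O(\la^{-\infty})$, and consequently $\sum_j\|S_je\|^2\lesssim r$.
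\end{proof}

\begin{proof}[Proof of \eqref{ball}]
Let $Z=\{z\}$, and suppose first that $\rho\ge\la^{-1/4}$. We use \eqref{first}. If $\gamma,\gamma'\in\Gamma(x)$ and $d(\gamma Z',\gamma'Z')\le r^{1/2}$, then for one choice of sign $|(\iota\pm\iota')v|\lesssim r^{1/2}|v|$ on $W$. By \eqref{minimal}, $\iota=\mp\iota'$. So the points $\gamma Z'$ split into boundedly many families to which Lemma~\ref{balls} applies. The sum in \eqref{amp} is therefore $O(r(1+R^Cr^{\delta/4}))=O(r)$. Since $B(z,r/2)\subset\N$, Lemma~\ref{mono} gives
$$\|e\|^2_{L^2(B(z,\rho))}\lesssim(\rho/r)\,m(\Y)\lesssim\rho R^{-1/2}\le\rho^{1+c/2}.$$
If $\la^{-1}\le\rho<\la^{-1/4}$, we combine this bound at radius $\la^{-1/4}$ with Lemma~\ref{mono}. The mass is then $O(\rho\la^{-c/8})=O(\rho^{1+c/8})$.
\end{proof}

\section{Proof of Theorem~\ref{thmLp}}

We treat small and large values of $|e|$ separately. For the former we use the Kakeya--Nikodym estimates of Sogge \cite{SKN} for $n=2$ and of Blair and Sogge \cite{BSK} for $n\ge3$. These provide a $p\in(2,p_c)$ and a $\kappa>0$ such that, on any compact manifold,
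$$\|e\|_{L^p}\lesssim\la^{\mu(p)}\sup_\sigma\|e\|^\kappa_{L^2(\T_{\la^{-1/2}}(\sigma))}.$$
By \eqref{tube}, $\int|e|^p\lesssim\la^{p\mu(p)-\delta}$ for some $\delta>0$. Let $\alpha_0=\la^{\frac{n-1}4+\e}$. Since $\frac{n-1}4(p_c-p)+p\mu(p)=1$, we can fix $\e>0$ so small that
\begin{equation}\label{low}
\int_{\{|e|\le\alpha_0\}}|e|^{p_c}\le\alpha_0^{p_c-p}\int|e|^p\lesssim\la^{1-\delta/2}.
\end{equation}

Next let $\alpha\ge\alpha_0$, and put $E=\{|e|>\alpha\}$ and $r=\la\alpha^{-\frac4{n-1}}$. If $E$ is nonempty, \eqref{sogge} with $p=\infty$ gives $r\gtrsim\la^{-1}$. We claim that, with $\delta$ now as in \eqref{ball},
\begin{equation}\label{weak}
|E|\lesssim r^{\frac{2\delta}{n+1}}\,\la\,\alpha^{-p_c}.
\end{equation}

Let $\K=\eta(\la-P)$, where $\eta$ is real, $\eta(0)=1$ and $\hat\eta\in C_0^\infty((-\e_0,\e_0))$. By \cite{Sef} and \cite[Lemma 2.2]{SCrit},
$$\|\K\|_{L^{p_c'}\to L^2}\lesssim\la^{1/p_c},\qquad|\K^2(z,y)|\lesssim\bigl(\la/d(z,y)\bigr)^{\frac{n-1}2}.$$
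Let $C_0$ be a large constant. Partition $M$ into sets $Q_j$ of diameter at most $C_0r$, each within distance $C_0r$ of boundedly many others. Put $E_j=E\cap Q_j$, $a_j={\bf 1}_{E_j}e/|e|$ and $a=\sum a_j$. Then $\alpha|E|\le(e,a)\le\|\K a\|$. Expand $\|\K a\|^2$, and use the kernel bound for the distant pairs. Since $(\la/r)^{\frac{n-1}2}=\alpha^2$, we find that
$$\alpha^2|E|^2\lesssim\sum_j\|\K a_j\|^2+C_0^{-\frac{n-1}2}\alpha^2|E|^2.$$
Fix $C_0$ so that the last term can be absorbed. By \eqref{ball},
$$|E_j|\lesssim\alpha^{-2}r^{1+\delta}=r^\delta\la\alpha^{-p_c}.$$
Therefore
$$\alpha^2|E|^2\lesssim\la^{2/p_c}\sum_j|E_j|^{2-2/p_c}\lesssim\la^{2/p_c}|E|\,\bigl(r^\delta\la\alpha^{-p_c}\bigr)^{1-2/p_c}.$$
As $1-2/p_c=\frac2{n+1}$, this is \eqref{weak}.

We have $r\le\la^{-4\e/(n-1)}$ when $\alpha\ge\alpha_0$. So summing \eqref{weak} over dyadic $\alpha$ shows that the integral of $|e|^{p_c}$ over $\{|e|>\alpha_0\}$ is $O(\la^{1-\delta'})$ for some $\delta'>0$. Together with \eqref{low} this proves \eqref{main}. The bounds for $2<p<p_c$ follow by interpolation with $L^2$. Those for $p>p_c$ follow from Bernstein's inequality $\|e\|_{L^p}\lesssim\la^{n(1/p_c-1/p)}\|e\|_{L^{p_c}}$. \qed

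\section{Proof of Theorem~\ref{thmQUE}}

The set $\X$ is countable. After passing to a subsequence, we may assume that the eigenvalues of each $T_\p$ converge to a limit $\tau_\p$, and that each pair $e_\la(\,\cdot\,,x)$, $e_\la(\,\cdot\,,x')$ has a joint semiclassical measure $\nu_{x,x'}$ on $S^*\Hn$. These measures form a positive semidefinite, $G(F)$-equivariant matrix. The diagonal entries are the lifts of the probability measure $\nu$, which is invariant under the geodesic flow. The sum of $\nu_{x'',x'}$ over the $\p$-neighbors $x''$ of $x$ equals $\tau_\p\nu_{x,x'}$.

Take a measure $\nu_0$ dominating all of the entries, and factor the matrix of densities:
$$d\nu_{x,x'}(\xi)=\bigl(\Phi(\xi,x),\Phi(\xi,x')\bigr)\,d\nu_0(\xi),$$
where $\Phi$ takes values in a Hilbert space. Then $T_\p\Phi=\tau_\p\Phi$ almost everywhere. By the remarks at the end of \S2, Proposition~\ref{key} holds for Borel sets $\N\subset S^*\Hn$, with $|e|^2\,dz$ replaced by the measures $\nu_{x,x}$.

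\begin{lemma}\label{null}
The unit covectors along a proper totally geodesic subspace of $\Hn$ form a null set for every $\nu_{x,x}$.
\end{lemma}

\begin{proof}
Suppose not. Take a counterexample of least dimension, let $W\subset V_\R$ be its span, and let $\N$ be its set of unit covectors. Let $H$ be the stabilizer of $W$ in $G(F)$. If $\gamma\notin H$, then $\N\cap\gamma\N$ is null, by minimality. So the map $H\backslash(\N\times\X)\to S^*M$ is injective off a null set, and $0<m(\X)\le1$.

The conditions that an operator be self-adjoint and commute with $H$ are linear over $F$. The orthogonal projection onto $W$ is a real solution which is not a scalar. Hence there is such a solution $\Theta$ defined over $F$. For good $\p$, Proposition~\ref{key} gives
$$m(\X)\lesssim m\bigl(\{x:\ \Theta L(x)_\p\not\subset L(x)_\p\}\bigr).$$
A given $x$ belongs to the set on the right for only finitely many $\p$. By dominated convergence the right side tends to zero as $q\to\infty$. This is a contradiction.
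\end{proof}

Let $G_1=SO(V_\R)$. Fix a plane of signature $(1,1)$ in $V_\R$. Let $A\cong\R^*$ be the split torus acting on it, and let $M_1\cong SO(n-1)$ be its pointwise stabilizer. Fix a prime $\p\notin S$ at which $G$ splits, and let $G_2=G(F_\p)$ and $K_\p=SO(L^0_\p)$. We use the following case of \cite[Theorem 1.1]{EL}.

\smallskip
{\em Let $\Gamma\subset G_1\times G_2$ be discrete, and let $\omega$ be an $A$-invariant probability measure on $\Gamma\backslash(G_1\times G_2)$. Assume that {\rm(a)} almost every ergodic component of $\omega$ has positive entropy, {\rm(b)} $\omega$ is $G_2$-recurrent, and {\rm(c)} almost every point has a finite stabilizer in $M_1\times G_2$. Then $\omega$ is an average of homogeneous measures, each invariant under a noncompact connected semisimple subgroup of $G_1$.}
\smallskip

The space $S^*M$ is the quotient of a finite union of spaces $\Gamma\backslash(G_1\times G_2)$ by the compact group generated by $M_1$, $-1\in A$ and $K_\p$. Lift $\nu$ to a measure $\omega$ invariant under this group. It is then $A$-invariant. We check the three hypotheses on each of these spaces that has positive measure.

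(a) By \eqref{tube}, the set of covectors lying over a tube of radius $r$ has $\nu$-measure $O(r^\delta)$. A two-sided Bowen ball for the times $|t|\le T$ lies over a tube of radius $O(\exp(-T))$. By the Brin--Katok formula \cite{BK}, almost every ergodic component has entropy at least $\delta/2$.

(b) Consider $T_\p$ on $\ell^2(\X_\p)$. By the spherical Plancherel formula \cite{Mac}, the spectral measure of a point mass is the image of an absolutely continuous measure on a torus under a nonconstant trigonometric polynomial. It therefore has no atoms. So for each $\e>0$ there is a polynomial $f$ with $f(\tau_\p)=1$ such that the rows of $f(T_\p)$ have squared norm at most $\e$. Since $\Phi=f(T_\p)\Phi$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{rec}
\nu_{x,x}\le\e\sum_{x'}\nu_{x',x'},
\end{equation}
where $x'$ ranges over a ball about $x$ in the neighbor graph at $\p$. If recurrence failed, there would be a set $E$ with $\omega(E)>0$ and $Eg\cap E=\emptyset$ for all $g\in G_2$ outside a compact set. We may replace $E$ by $EK_\p$. Then, for every point $y$, the number of cosets $gK_\p$ with $yg\in E$ is at most a constant $C_E$. Integrating the lift of \eqref{rec} over $E$ and changing the order of summation gives $\omega(E)\le\e C_E$. As $\e$ is arbitrary, this is impossible.

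(c) If a point has a nontrivial stabilizer in $M_1\times G_2$, its geodesic lies in $\ker(\gamma-1)_\R$ for some $\gamma\ne1$ in $G(F)$. By Lemma~\ref{null}, such points form a null set.

Now project $\omega$ to $G(F)\backslash(G_1\times\X)$, which is a finite union of compact quotients $\Gamma_0\backslash G_1$. The image is an average of measures $\omega_\alpha$, each invariant under a noncompact semisimple group. By the pointwise ergodic theorem, we may replace almost every $\omega_\alpha$ by the limit of its averages along the flow $a_t\in A$. This limit is invariant under the flow. It is also invariant under a one-parameter unipotent group normalized by the flow. Indeed, the Lie algebra of the semisimple group lies in no parabolic subalgebra, so it has an element with a nonzero component in the expanding root space, and the normalized conjugates of this element converge to that component.

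By the theorems of Ratner \cite{Ratner} and Mozes \cite{Mozes}, an ergodic probability measure for such a two-dimensional group is the Haar measure on a closed orbit $\Gamma_0gG'$. Here $G'$ is closed and connected and contains a copy of $SO(2,1)^0$ that contains the flow. Such a group is the product of $SO(W)^0$, for an indefinite subspace $W$ containing our fixed plane, and a compact group acting on $W^\perp$. The geodesics belonging to the orbit lie in the totally geodesic subspace defined by $gW$. That subspace is determined by the finitely generated group $\Gamma_0\cap gG'g^{-1}$, which acts cocompactly on it. So only countably many such subspaces occur, and by Lemma~\ref{null} the proper ones carry no mass. Almost every ergodic component is therefore invariant under the identity component of $G_1$. This proves the theorem. \qed

\section{Concluding remarks}

The exponent $\delta$ produced by our argument is small, mainly because of Lemma~\ref{hull}, and we have not tried to compute it. There is a limit to what can be true for large $p$. Rudnick and Sarnak \cite{RS}, for $n=3$, and Donnelly \cite{Don}, for $n\ge5$, found congruence hyperbolic manifolds on which sup-norms of eigenfunctions grow like a power of $\la$. It would be interesting to know the best exponent in \eqref{main}.

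In odd dimensions there are arithmetic hyperbolic manifolds that do not come from quadratic forms, and we have not treated these. The identity \eqref{identity} is quite general, and the orthogonal group enters through the proof of \eqref{comm}. An analog of that bound for other groups should be useful for complex hyperbolic manifolds, and for the sup-norm problem on groups that are not quasi-split.

Finally, the Hecke operators are essential in everything above. Whether \eqref{main} holds for all eigenfunctions on every compact manifold of negative curvature remains open.

\end{document}
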